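\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\on}{\operatorname}
\newcommand{\sssec}{\subsubsection}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\DD}{\mathbb D}
\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sT}{\mathsf T}
\newcommand{\sV}{\mathsf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\HH}{\on{HH}}
\newcommand{\hh}{\on{hh}}
\newcommand{\End}{\on{End}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Fun}{\on{Fun}}
\newcommand{\Bl}{\on{Bl}}
\newcommand{\Sw}{\on{Sw}}
\newcommand{\ch}{\on{ch}}
\newcommand{\KGL}{\on{KGL}}
\newcommand{\GGL}{\on{GGL}}
\newcommand{\op}{{\on{op}}}
\newcommand{\sg}{{\on{sg}}}
\newcommand{\rl}{\on{r}^\ell}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
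\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{uncor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\title{The To\"en--Vezzosi conjecture and a non-commutative conductor formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Hochschild homology of the monoidal singularity category of a discrete valuation ring of positive residue characteristic, and prove the conjecture of To\"en--Vezzosi on its $\ell$-adic cohomology. We deduce a Bloch conductor formula for regular dg-categories satisfying a K\"unneth condition, and we verify this condition for coherent algebras of finite global dimension on arithmetic schemes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

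The non-commutative approach to Bloch's conductor formula, due to To\"en--Vezzosi \cite{TV} and Beraldo--Pippi \cite{BP24,BP25}, uses dg-categories to prove a statement about schemes. In this paper we prove a conductor formula for the dg-categories themselves.

\subsection{Overview}

\sssec{}
The traces of \cite{TV,BP24} take values in a dg-category $\HH(\sB/A)$, which depends only on the base ring $A$. It is not computed in those papers. We identify it with a category of modules over differential operators.

\sssec{}
This has three consequences.
\begin{enumerate}
\item The conjecture of To\"en--Vezzosi on the $\ell$-adic cohomology of $\HH(\sB/A)$ holds (Theorem \ref{A}).
\item Every regular dg-category has a Bloch number (Theorem \ref{B}). Under a K\"unneth condition, this number is given by the conductor formula (Theorem \ref{C}).
\item For generically smooth coherent algebras of finite global dimension, the formula holds unconditionally, in every dimension (Theorem \ref{D}).
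\end{enumerate}

\sssec{}
We do not remove the K\"unneth condition in general. To do so would require, in particular, the finiteness of the $\ell$-adic realization of every smooth and proper dg-category over the residue field. To our knowledge this is open.

\subsection{Some basic notation}

\sssec{}
Let $A$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $K$, and algebraically closed residue field $k$ of characteristic $p>0$. The characteristic of $K$ is arbitrary. Put $S=\on{Spec}A$, with closed point $i:s\to S$, generic point $j:\eta\to S$ and geometric generic point $\bar\eta$. Fix a prime $\ell\neq p$.

\sssec{}
For a finite Galois extension $L/K$, we write $\Gamma$ for the Galois group, $A'$ for the ring of integers and $\pi'$ for a uniformizer. The Artin character is
\[
\on{ar}(1)=\on{length}\Omega^1_{A'/A},\qquad
\on{ar}(g)=-\on{length}A'/(g\pi'-\pi')\quad(g\ne1).
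\]

\subsection{Bloch conductor formula}

\sssec{}
Let $X$ be a regular, flat, proper and generically smooth $S$-scheme, and let $\Bl(X/S)$ be the localized self-intersection of its diagonal. Bloch \cite{Bl} conjectured that
\begin{equation}\label{bloch}
\Bl(X/S)=\chi(X_s)-\chi(X_{\bar\eta})-\Sw H^*(X_{\bar\eta},\Ql).
\end{equation}

\begin{rmk}
The main earlier results are the following.
\begin{itemize}
\item Bloch \cite{Bl} treated relative dimension one.
\item Kato--Saito \cite{KS} treated the case where $(X_s)_{\on{red}}$ has normal crossings.
\item Saito \cite{Sa} treated projective schemes in equal characteristic.
\item Beraldo--Pippi treated hypersurfaces in \cite{BP24}, obtaining the Deligne--Milnor formula, and the general case in \cite{BP25}.
\end{itemize}
\end{rmk}

\subsection{The To\"en--Vezzosi conjecture}

\sssec{}
Let $G=s\times_Ss$ be the derived self-intersection. Convolution makes
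\[
\sB^+=\Coh(G)=\End_A(\Perf k),\qquad \sB=\Coh(G)/\Perf(G)
\]
into monoidal $A$-linear dg-categories. Put $\HH(\sB/A)=\sB\otimes_{\sB\otimes_A\sB^{\on{rev}}}\sB$, and let $[1]$ be the image of the unit in it. Let $\rl$ be the $\ell$-adic realization of dg-categories \cite{BRTV}.

To\"en and Vezzosi conjectured that $H^0(S,\rl\HH(\sB/A))\simeq\Ql$; see \cite[\S1.6]{BP24} and \cite[Remark 5.2.3]{TV}.

\sssec{}
Let $\DD$ be Grothendieck's ring of differential operators on $\Z[u^{\pm1}]$. It is generated by $u^{\pm1}$ and the operators $\frac1{n!}(d/du)^n$. We regard it as a dg-algebra with zero differential, with $u$ in cohomological degree $2$. A subscript $s$ denotes the subcategory of objects killed by a power of $\pi$.

\begin{mainthm}\label{A}
There is an $A$-linear equivalence
\[
\HH(\sB/A)\simeq\Perf(A\otimes\DD)_s
\]
which sends $[1]$ to $k\otimes\DD$. Moreover,
\[
K_0\big(\HH(\sB/A)\big)=\Z[1/p]\cdot[1],\qquad
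H^0\big(S,\rl\HH(\sB/A)\big)=\Ql\cdot\ch[1],
\]
and these modules are free of rank one.
\end{mainthm}

\begin{rmk}
In \cite[\S6.3]{BP24} and \cite{BP25}, numbers are extracted by means of dg-functors from $\HH(\sB/A)$ to $2$-periodic torsion complexes, sending $[1]$ to $k[u^{\pm1}]$. With Hochschild homology formed over $A$ as above, Theorem \ref{A} excludes such functors, since no homomorphism $\Z[1/p]\to\Z$ sends $1$ to $1$.

The obstruction is visible on the Hochschild homology $k\langle\sigma\rangle$ of $k$ over $A$. There, cap product with $u$ and multiplication by $\sigma$ have commutator $1$. Thus in equal characteristic $\sB$ is symmetric monoidal over $k$, but not over $A$.

The functional on $\ell$-adic cohomology that those functors are meant to induce does exist, by Theorem \ref{A}; see Remark \ref{cat}. We use neither functor.
\end{rmk}

\subsection{The non-commutative conductor formula}

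\begin{defn}
An $A$-linear dg-category $\sT$ is \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] Its complexes of morphisms are perfect over $A$.
\item[(R2)] Every $A$-linear functor $\sT^\op\to\Perf A$ is representable, and every $A$-linear functor $\sT\to\Perf A$ is corepresentable.
\item[(R3)] The identity lies in the thick subcategory of $\End_A(\sT)$ generated by the functors that factor through $\Perf A$ or $\Perf k$.
\end{itemize}
\end{defn}

Properness is thus part of the definition. Allowing only $\Perf A$ in (R3) gives the smooth and proper dg-categories over $A$.

\sssec{}
For $F\in\End_A(\sT)$, let $\hh_n(\sT,F)$ be the Hochschild homology of $\sT$ over $A$ with coefficients in $F$.

\begin{mainthm}\label{B}
Let $\sT$ be regular and $F\in\End_A(\sT)$. There is $n_0$ such that $\hh_n(\sT,F)$ has finite length for $n\ge n_0$. The limit
\[
\Bl(\sT,F):=\lim_{N\to\infty}\frac1N\sum_{n=n_0}^{2N}(-1)^n\on{length}\hh_n(\sT,F)
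\]
exists and belongs to $\Z[1/p]$.
\end{mainthm}

We put $\Bl(\sT)=\Bl(\sT,\on{id})$. This extends Kato--Saito's description of $\Bl(X/S)$ by stable Tor sheaves; see Remark \ref{KS}.

\sssec{}
The realization $\rl(\sT)$ is a $2$-periodic complex of sheaves on $S$, that is, a module over $\Ql(\beta)=\bigoplus_n\Ql(n)[2n]$. Let $\cS_L$ be the thick subcategory of such modules generated by $\rl(\Perf k)$ and $\rl(\Perf A')$. For $M\in\cS_L$, put
\[
\on{c}(M)=\chi(M_s)-\chi(M_{\bar\eta})-\Sw(M_{\bar\eta}),
\]
where each term is computed on the virtual space $H^0-H^1$.

\begin{defn}\label{adm}
A regular dg-category $\sT$ is \emph{admissible} if there is $L$ such that $\rl(\sT)\in\cS_L$ and, for $\sV=\sT\times\Perf k\times\Perf A'$, the natural map
\[
\alpha:R\Gamma\big(S,\rl\End_A(\sV)\big)\longrightarrow\End_{\Ql(\beta)}(\rl\sV)
\]
is an equivalence.
\end{defn}

This K\"unneth condition is modelled on the admissibility of \cite{TV}. It allows arbitrary wild ramification.

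\begin{mainthm}\label{C}
If $\sT$ is regular and admissible, then
\[
\Bl(\sT)=\chi\big(\rl(\sT)_s\big)-\chi\big(\rl(\sT)_{\bar\eta}\big)-\Sw\big(\rl(\sT)_{\bar\eta}\big).
\]
\end{mainthm}

\subsection{The case of coherent algebras}

\sssec{}
Let $\cA$ be a coherent algebra on a projective $S$-scheme, which may be singular. The prime spectrum of $\cA$ can be cut into finitely many schemes carrying Azumaya algebras (\S\ref{strata}). Let $Z$ be their disjoint union.

\begin{mainthm}\label{D}
Suppose that $\cA$ is flat over $A$, that it has finite global dimension on affine opens, and that $\Perf(\cA_\eta)$ is smooth over $K$. Then $\Perf\cA$ is regular and admissible, and
\[
\Bl(\Perf\cA)=\chi_c(Z_s)-\chi_c(Z_{\bar\eta})-\Sw H^*_c(Z_{\bar\eta},\Ql).
\]
Every full subcategory of $\Perf\cA$ whose inclusion has both adjoints is also regular and admissible.
\end{mainthm}

For $\cA=\mathcal O_X$ this recovers \eqref{bloch} for projective $X$, which is not used in the proof. In relative dimension zero it gives a conductor--discriminant formula.

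\begin{uncor}
Let $\cA$ be an $A$-order of finite global dimension in a separable $K$-algebra with centre $L_1\times\dots\times L_t$. If $\cA$ has $r$ simple modules, then
\[
\Bl(\Perf\cA)=r-t-\sum_a v_K(\on{disc}L_a/K).
\]
\end{uncor}

Indeed, $Z_s$ has $r$ points, and the permutation representation of $L_a$ has dimension plus Swan conductor equal to $1+v_K(\on{disc}L_a/K)$.

\begin{rmk}
Several ideas are borrowed. The use of $\sB$ is due to \cite{TV}. The use of $A'$, and the appearance of the Artin character as a trace, come from \cite{TV,BP24}. Section \ref{s3} follows the description of traces of convolution categories by loop spaces in \cite{BNP}; for links with differential operators in characteristic zero, see \cite{Be,BLR}. The d\'evissage in Proposition \ref{reg} follows Lunts \cite{Lu}.
\end{rmk}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{s2} collects facts on traces and realizations.
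\item Section \ref{s3} proves Theorem \ref{A}.
\item Section \ref{s4} establishes a Morita equivalence and proves Theorem \ref{B}.
\item Section \ref{s5} proves Theorem \ref{C} and a criterion for admissibility.
\item Section \ref{s6} proves Theorem \ref{D}.
\end{itemize}

\section{Preliminaries and notation}\label{s2}

\subsection{Conventions}

\sssec{}
Dg-categories are small and taken up to Morita equivalence. In particular, quotients are idempotent completed. Functors and tensor products are derived, unless we say otherwise. We write $\Coh$ for the bounded derived category of coherent modules.

\sssec{}
We write $C(\sT/R)$ for the Hochschild complex of an $R$-linear dg-category. This is a symmetric monoidal functor with values in complexes with a circle action. The notation $\HH(\sE/A)$ is reserved for the colimit of the cyclic bar construction of a \emph{monoidal} dg-category $\sE$. It is a dg-category, generated by the images $[x]$ of the objects $x\in\sE$.

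\subsection{Hochschild homology of monoidal dg-categories}

\begin{lem}\label{quot}
Let $\mathsf I\subset\sE$ be a thick two-sided ideal. Then $\HH((\sE/\mathsf I)/A)$ is the quotient of $\HH(\sE/A)$ by the objects $[x]$ with $x\in\mathsf I$.
\end{lem}

\begin{proof}
The category $(\sE/\mathsf I)^{\otimes(n+1)}$ is the quotient of $\sE^{\otimes(n+1)}$ by the pure tensors with a factor in $\mathsf I$. The product of the factors of such a tensor lies in $\mathsf I$. So the two categories have the same universal property.
\end{proof}

The next lemma is a case of the comparison of horizontal and vertical traces; compare \cite[\S3]{BCHN}.

\begin{lem}\label{fubini}
Suppose that $\sE$ is generated by its unit. Then $\HH(\sE/A)$ is generated by $[1]$, and $\End([1])\simeq C(\sE/A)$, with the product induced by the monoidal structure. This equivalence is compatible with the maps from $\End_\sE(1)$.
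\end{lem}

\begin{proof}
The functor $R\mapsto(\Perf R,R)$ from algebras to pointed dg-categories is fully faithful and symmetric monoidal, and preserves geometric realizations \cite[\S4.8.5]{HA}. Hence $\sE=\Perf R$ for an $\mathbb E_2$-algebra $R$. Its two products are composition $m_1$ and the monoidal product $m_2$.

The algebra $\End([1])$ is the Hochschild complex of $(R,m_2)$, with product $m_1$. A quarter turn is an automorphism of the little discs operad homotopic to the identity. It identifies $(R,m_1,m_2)$ with $(R,m_2,m_1^\op)$. Hochschild complexes are naturally unchanged on passing to opposite algebras. So $\End([1])$ is also the Hochschild complex of $(R,m_1)$, with product $m_2$.
\end{proof}

\subsection{Realizations}

\sssec{}
We use the following facts from \cite{BRTV} and \cite[\S\S2.2--2.3]{TV}. The motivic realization of $\sT$ is a $\KGL_S$-module representing $U\mapsto KH(\sT\otimes_A\Perf U)$ on smooth $S$-schemes. Its $\ell$-adic realization is $\rl(\sT)$, a $\Ql(\beta)$-module in the ind-completion of the category of constructible complexes.

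The functor $\rl$ is lax symmetric monoidal, localizing and $\mathbb A^1$-invariant, and it preserves filtered colimits. For $q:Y\to S$ proper, $\rl(\Perf Y)=q_*\Ql(\beta)$. There is a natural multiplicative Chern character $\ch:K_0(\sT)\to H^0(S,\rl\sT)$.

We also use that $\ell$-adic realization commutes with the six operations on constructible rational motives \cite[\S7.2]{CD}.

\subsection{Periodic sheaves on the trait}

\sssec{}
Let $\mathcal P$ be the finite set of simple perverse sheaves $i_*\Ql$ and $(R^0j_*\rho)[1]$, where $\rho$ is an irreducible $\Ql$-representation of $\Gamma$. The objects $P(\beta)$, $P\in\mathcal P$, generate $\cS_L$ as a thick subcategory. If $F$ is constructible and the inertia group of $L$ acts unipotently on its generic cohomology, then $F(\beta)\in\cS_L$.

Tate twists are trivial, since $k$ is algebraically closed. By periodicity, $\on c$ is additive in triangles.

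\begin{lem}\label{K0}
The classes of the $P(\beta)$, $P\in\mathcal P$, generate $K_0(\cS_L)$.
\end{lem}

\begin{proof}
First, $\Hom(P,P'[n])=0$ for $P,P'\in\mathcal P$ and $n\ge2$. For $i_*\Ql$ and $\Ql[1]$, this follows from $i^!\Ql=\Ql(-1)[-2]$. For $\rho\ne1$ we have $j_!\rho=Rj_*\rho$. So the remaining groups vanish or are cohomology groups of the inertia group, which has $\ell$-cohomological dimension one.

Work in the ind-completion of the thick subcategory generated by $\mathcal P$, with its perverse t-structure. An object $N$ in degrees $\le-2$ is a filtered colimit of bounded objects in these degrees. Hence $\Hom(P,N)=0$. It follows that $\Hom(P,M)\to\Hom(P,{}^pH^0M)$ is surjective for every $M$. It also follows that an object with no perverse cohomology is zero.

For $M\in\cS_L$, the object ${}^pH^0M\oplus{}^pH^1M$ has finite length. If $M\neq0$, then after a shift there is an injection $P\to{}^pH^0M$ with $P\in\mathcal P$. Lift it to $M$, and extend it to a linear map $P(\beta)\to M$. This map is injective on all perverse cohomology, so its cone has smaller length. We conclude by induction.
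\end{proof}

\section{The Hochschild homology of $\sB$}\label{s3}

We first compute over $\Z[z]$, and then change base along $z\mapsto\pi$. In this section degrees are homological, so that $u$ has degree $-2$.

\subsection{The universal case}

\sssec{}
Let $P=\Z[z]$, and regard $\Z=P/z$ as a $P$-algebra. Then $\Z\otimes_PA=k$, and $\Z\otimes_P\Z$ is exterior on a class of degree $1$. Put
\[
\sB^+_P=\End_P(\Perf\Z)=\Coh(\Z\otimes_P\Z).
\]
This category is generated by its unit. The endomorphisms of the unit have homology $\Z[u]$, so they form the free associative algebra on $u$.

Base change gives a monoidal functor $\sB^+_P\otimes_PA\to\sB^+$. Both sides are generated by the unit, and the functor identifies its endomorphisms with $k[u]$. So it is an equivalence.

\sssec{}
We have $C(P/\Z)=P\otimes\Lambda$, where $\Lambda=\Z\oplus\Z\,dz$ and $dz$ has degree $1$. Apply $C(-/\Z)$ to the $P$-linear action of $\sB^+_P$ on $\Perf\Z$. This gives a circle-equivariant map of $P\otimes\Lambda$-algebras
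\[
\varphi:C(\sB^+_P/\Z)\longrightarrow E:=\End_{P\otimes\Lambda}(\Z)=\End_P(\Z)\otimes\End_\Lambda(\Z).
\]
Here $H_*E=\Z[\partial,\varepsilon]/(\varepsilon^2)$, with $\partial$ in degree $-2$ and $\varepsilon$ in degree $-1$.

\begin{prop}\label{phi}
The map $\varphi$ is an equivalence, and $\varphi(u)=\pm\partial$.
\end{prop}

\begin{proof}
\emph{Step 1.} Write $\varphi(u)=m\partial$ with $m\in\Z$. Change base along $P\otimes\Lambda\to P$. The module $\Z$ becomes
\[
C(\Z/P)=\Z\otimes_{\Z\otimes_P\Z}\Z,
\]
and $u$ acts by the cap product of Hochschild cohomology on Hochschild homology. Over an exterior algebra on a class of degree $1$, the generator of $\on{Ext}^2$ maps $\on{Tor}_2$ isomorphically to $\on{Tor}_0$. Hence $m=\pm1$.

\emph{Step 2.} Let $I$ be the augmentation ideal of $P\otimes\Lambda$. The complex $E$ is equivariantly dual to
\[
\Z\otimes_{P\otimes\Lambda}\Z=\Z\oplus(I\otimes_{P\otimes\Lambda}\Z)[1].
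\]
The equivariant map $I\to I\otimes_{P\otimes\Lambda}\Z$ sends $z$ and $dz$ to generators of $H_0$ and $H_1$. Connes' operator sends $z$ to $dz$. By duality, it maps $H_{-2}E$ isomorphically to $H_{-1}E$. Since $\varphi$ is equivariant, its image contains $\varepsilon$.

\emph{Step 3.} Thus $H_*\varphi$ is a surjective ring homomorphism. The Hochschild homology of the free algebra $\Z[u]$ has basis $u^n$, $u^n\,du$ for $n\ge0$. So both sides are $\Z$ in each degree $\le0$ and vanish otherwise. The surjection is therefore bijective.
\end{proof}

\subsection{Differential operators}

\sssec{}
Let $\Z\langle\sigma\rangle$ be the divided power algebra on a class of degree $2$, and let $\partial\sigma^{[n]}=\sigma^{[n-1]}$. Let $\DD^+$ be the ring of operators on it with basis $\sigma^{[n]}\partial^m$. We have $[\partial,\sigma^{[n]}]=\sigma^{[n-1]}$. The assignment
\[
\partial\mapsto u,\qquad\sigma^{[n]}\mapsto\tfrac1{n!}(-d/du)^n
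\]
identifies $\DD^+$ with the differential operators on $\Z[u]$. Its Ore localization at $u$ is $\DD$.

\begin{lem}\label{weyl}
There is an equivalence of algebras $\End_\Lambda(\Z)\otimes_\Lambda\Z\simeq\DD^+$ which preserves $\partial$.
\end{lem}

\begin{proof}
The complex $\Lambda\otimes\Z\langle\sigma\rangle$, with differential $dz\cdot\partial$, is a semi-free resolution of $\Z$. Its $\Lambda$-linear endomorphisms contain the dg-algebra $W=\Lambda\otimes\DD^+$, with differential $dz\cdot[\partial,-]$.

The operator $[\partial,-]$ on $\DD^+$ is surjective with kernel $\Z[\partial]$. So $W\to\End_\Lambda(\Z)$ is a quasi-isomorphism. The filtration by the degree in $\sigma$ shows that $W$ is semi-free over $\Lambda$. Finally, $W\otimes_\Lambda\Z=\DD^+$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

\sssec{}
By Proposition \ref{phi} and Lemma \ref{weyl},
\[
C(\sB^+/A)=C(\sB_P^+/\Z)\otimes_{P\otimes\Lambda}A\simeq\End_A(k)\otimes\DD^+.
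\]
Since $k$ generates $\Perf(A)_s$, Lemma \ref{fubini} gives $\HH(\sB^+/A)\simeq\Perf(A\otimes\DD^+)_s$.

The ideal $\Perf(G)$ is generated, as a thick subcategory, by the cone of $u$ on the unit. By Lemma \ref{quot}, passing to $\HH(\sB/A)$ kills the cone of $u$ on $[1]$. This inverts $u$, and proves the first assertion.

\sssec{}
The degree zero part of $\DD$ is the ring $\on{Int}$ of integer-valued polynomials in $u\,d/du$. Thus $\DD=\on{Int}\rtimes u^\Z$, where $u$ translates the variable by $1$. Put
\[
R_n=\on{Map}(\Z/p^n,A)\rtimes u^\Z,\qquad \widehat R=\on{Cont}(\Z_p,A)\rtimes u^\Z.
\]
By Mahler's theorem, $\on{Int}\otimes k$ is the ring of locally constant functions $\Z_p\to k$. So the maps of flat $A$-algebras
\[
A\otimes\DD\longrightarrow\widehat R\longleftarrow\varinjlim R_n
\]
are isomorphisms modulo $\pi$. They become equivalences after tensoring with $\End_A(k)$, and therefore
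\begin{equation}\label{colim}
\HH(\sB/A)\simeq\varinjlim_n\Perf(R_n)_s.
\end{equation}

\sssec{}
Let $e\in R_n$ be the characteristic function of $0$. The free module $R_n$ is a sum of $p^n$ even shifts of $eR_n$, and $eR_ne=A[v^{\pm1}]$ with $v=u^{p^n}$. Hence
\[
\Perf(R_n)_s\simeq\Perf(A[v^{\pm1}])_s,\qquad [k\otimes_AR_n]=p^n\,[k[v^{\pm1}]].
\]

The graded ring $A[v^{\pm1}]$ has graded global dimension one. So each object of this category is a finite sum of shifts of modules $(A/\pi^m)[v^{\pm1}]$, and $k[v^{\pm1}]$ generates $K_0$. The alternating sum of lengths over one period shows that $K_0=\Z$.

The transition functors in \eqref{colim} preserve the objects $k\otimes_AR_n$. This gives $K_0(\HH(\sB/A))=\Z[1/p]\cdot[1]$.

\sssec{}
Tensor $\Perf(A)_s$ with the localization sequence
\[
\Perf(\End_{\Z[v]}(\Z))\longrightarrow\Perf\Z[v]\longrightarrow\Perf\Z[v^{\pm1}].
\]
The first two algebras are $\mathbb A^1$-homotopy equivalent to $\Z$, by scaling their generators. By d\'evissage, the first two terms thus have realization $\rl(\Perf(A)_s)=i_*\Ql(\beta)$. The map between them is induced by the cone of $v$. It is zero, because $v$ has even degree. Hence
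\[
\rl(\Perf(R_n)_s)\simeq i_*\Ql(\beta)\oplus i_*\Ql(\beta)[1].
\]
Its $H^0$ is a line, spanned by $\ch(k[v^{\pm1}])$ and so also by $\ch(k\otimes_AR_n)$. Passing to the colimit \eqref{colim} finishes the proof. \qed

\section{The Bloch number of a regular dg-category}\label{s4}

\subsection{A Morita equivalence}

\sssec{}
The category $\Perf k$ is regular, and so is a finite product of regular categories. In this section $\sV$ is a regular dg-category with $\Perf k$ as a direct factor.

Let $\sE=\End_A(\sV)$. Let $\sE^\sg$ be its quotient by the thick ideal generated by the functors that factor through $\Perf A$. If $e$ is the projector onto $\Perf k$, then $e\sE^\sg e=\sB$.

By (R1) and (R2), every object of $\sE$ has a left and a right adjoint in $\sE$. These adjunctions pass to $\sE^\sg$.

\begin{prop}\label{morita}
Composition is an equivalence $\sE^\sg e\otimes_\sB e\sE^\sg\to\sE^\sg$. Consequently $\HH(\sE^\sg/A)\simeq\HH(\sB/A)$, with $[e]$ corresponding to $[1]$.
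\end{prop}

\begin{proof}
Let $R=\End(e)$ in $\sB$. Since $e$ generates $\sB$, we have
\[
\Hom(e,ab)=\Hom(e,a)\otimes_R\Hom(e,b)\qquad(a,b\in\sB).
\]
Take $x,x'\in\sE^\sg e$ and $y,y'\in e\sE^\sg$. Let $x^r$ be the right adjoint of $x$, and $y^l$ the left adjoint of $y$. Then
\[
\Hom(xy,x'y')=\Hom\big(e,(x^rx')(y'y^l)\big)=\Hom(x,x')\otimes_R\Hom(y,y').
\]
The last term is the complex of morphisms from $x\otimes y$ to $x'\otimes y'$ in the tensor product over $\sB$. So composition is fully faithful. Its image is a thick two-sided ideal, which contains the unit by (R3). Hence it is an equivalence.

The left module $\sE^\sg e$ is a direct summand of $\sE^\sg$, so $e\sE^\sg\otimes_{\sE^\sg}\sE^\sg e=\sB$. Tensor the bimodules $\sE^\sg e$ and $e\sE^\sg$ over both algebras. The two possible orders give the two Hochschild homologies.
\end{proof}

\sssec{}
By Theorem \ref{A}, each $F\in\sE$ now has a class
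\[
\on{tr}(F)\in K_0(\HH(\sE^\sg/A))=\Z[1/p].
\]

\subsection{Proof of Theorem \ref{B}}

\sssec{}
Let $\mathsf Q^+$ be the category of complexes of $A$-modules whose homology $H_n$ has bounded length for $n\gg0$. Let $\mathsf Q$ be its quotient by the complexes with $H_n=0$ for $n\gg0$.

The germ at infinity of the sequence $(H_n)$ is a homological functor. It takes values in the abelian category of sequences of modules of bounded length, modulo finitely supported sequences. So it extends to the idempotent completed quotient $\mathsf Q$. For a non-principal ultrafilter $\omega$ on $\mathbb N$, put
\[
\chi_\omega(M)=\lim_{N\to\omega}\frac1N\sum_{n=n_0}^{2N}(-1)^n\on{length}H_n(M).
\]
Truncating a long exact sequence produces a bounded error. Thus $\chi_\omega:K_0(\mathsf Q)\to\mathbb R$ is a homomorphism.

\begin{prop}\label{mean}
For $F\in\sE$, the limit $\Bl(\sV,F)$ exists and equals $\on{tr}(F)$.
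\end{prop}

\begin{proof}
The category $\on{Ind}\sV$ is dualizable over $A$. The trace of its endofunctors augments the cyclic bar construction of $\sE$. This gives a functor
\[
\tau:\HH(\sE/A)\longrightarrow D(A),\qquad H_n(\tau[F])=\hh_n(\sV,F).
\]

If $F=xy$ factors through $\Perf A$, then $\tau[F]=yx(A)$ is perfect. If $F=xy$ factors through $\Perf k$, then $\tau[F]=\tau[yx]$ with $yx\in\sB^+$. In this case $\tau[F]$ lies in the thick subcategory generated by
\[
\tau[e]=C(k/A)=k\langle\sigma\rangle.
\]
By (R3), functors of these two kinds generate $\sE$. So $\tau$ takes values in $\mathsf Q^+$. By Lemma \ref{quot}, it induces a functor $\HH(\sE^\sg/A)\to\mathsf Q$.

We obtain a homomorphism $\chi_\omega\circ\tau:\Z[1/p]\to\mathbb R$. It sends $1$ to $\chi_\omega(k\langle\sigma\rangle)=1$, so it is the inclusion. Therefore $\chi_\omega(\tau[F])=\on{tr}(F)$ for every $\omega$. A bounded sequence with the same limit along all non-principal ultrafilters converges.
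\end{proof}

Theorem \ref{B} follows on taking $\sV=\sT\times\Perf k$ and extending $F$ by zero.

\subsection{Comparison with the classical invariants}

\begin{lem}\label{artin}
For $g\in\Gamma$, we have $\Bl(\Perf A',g)=-\on{ar}(g)$.
\end{lem}

\begin{proof}
Write $A'=A[x]/(f)$ with $x=\pi'$. The diagonal bimodule has a periodic free resolution of rank one. Its differentials are alternately $x_1-x_2$ and $(f(x_1)-f(x_2))/(x_1-x_2)$.

For $g=1$ these specialize to $0$ and $f'(\pi')$. In positive degrees, the homology is $A'/f'(\pi')$ in odd degrees and zero in even degrees. For $g\ne1$ they specialize to $\pm(g\pi'-\pi')$ and $0$. The homology is then $A'/(g\pi'-\pi')$ in even degrees and zero in odd degrees.
\end{proof}

\begin{rmk}\label{KS}
For projective $X$ as in \eqref{bloch}, we have $\Bl(\Perf X)=\Bl(X/S)$. To see this, let $\mathcal T_b=\mathcal Tor_b^{X\times_SX}(\mathcal O_X,\mathcal O_X)$. By \cite[Theorem 3.2.1, Corollary 3.4.5, \S5.1]{KS}, for $b\gg0$ these sheaves live on the singular locus and satisfy $\mathcal T_{b+2}\simeq\mathcal T_b\otimes\mathcal L$, with $\mathcal L$ numerically trivial. Moreover $\chi(\mathcal T_{2b})-\chi(\mathcal T_{2b+1})=\Bl(X/S)$.

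Numerically trivial line bundles form a bounded family, so the groups $H^a(X,\mathcal T_b)$ have bounded length for $b\gg0$. The spectral sequence $H^a(X,\mathcal T_b)\Rightarrow\hh_{b-a}$ gives the claim.
\end{rmk}

\begin{rmk}\label{cat}
For $\sV=\Perf X\times\Perf k$, Proposition \ref{morita} provides a duality datum for the $\sB$-module $\Coh(X_s)/\Perf(X_s)$. Duality data are unique, so $\on{tr}$ is the class of the $\sB$-linear trace of \cite{TV}. Hence the isomorphism of Theorem \ref{A} sends the categorical Bloch class of $X$ to $\Bl(X/S)$. By Lemma \ref{artin}, it sends the categorical Artin character to the Artin character, as predicted in \cite[\S1.6]{BP24}.
\end{rmk}

\section{The conductor formula}\label{s5}

\subsection{Proof of Theorem \ref{C}}

\sssec{}
Take $L$ and $\sV$ as in Definition \ref{adm}. The category $\Perf A'$ is regular by Proposition \ref{reg}, whose proof is independent of this section. So Section \ref{s4} applies to $\sV$.

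Consider the ring spectrum $R=R\Gamma(S,\rl\sE)$. The lax symmetric monoidal structure of $\rl$ maps the cyclic bar construction of $R$ to the realization of that of $\sE$. With Proposition \ref{morita} and Theorem \ref{A}, we obtain
\[
\theta:\pi_0\on{THH}(R)\to H^0(S,\rl\HH(\sE/A))\to H^0(S,\rl\HH(\sE^\sg/A))=\Ql.
\]
On $\pi_0R$ this map is induced by $\sE\to\HH(\sE^\sg/A)$, so it is $\Ql$-linear there. By Proposition \ref{mean},
\begin{equation}\label{theta}
\theta(\ch F)=\Bl(\sV,F)\qquad(F\in\sE).
\end{equation}

\sssec{}
By admissibility, $R=\End(\rl\sV)$ and $\rl\sV$ generates $\cS_L$. Hence $\Perf R\simeq\cS_L$. Composing the Dennis trace with $\theta$ gives a homomorphism
\[
t:K_0(\cS_L)\longrightarrow\Ql.
\]
It sends the summand of $\rl\sV$ cut out by an idempotent $a\in\pi_0R$ to $\theta(a)$. In particular, $t(\rl\sT)=\Bl(\sT)$ by \eqref{theta}.

It remains to prove that $t=\on c$. By Lemma \ref{K0}, it is enough to check this on a non-zero multiple of each $P(\beta)$, $P\in\mathcal P$.

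\sssec{}
For the skyscraper sheaf, $t(i_*\Ql(\beta))=\theta(\ch e)=1=\on c(i_*\Ql(\beta))$.

Now let $W$ be an isotypic component of the regular representation $\Ql[\Gamma]$, with character $\chi_W$. Its central idempotent is $|\Gamma|^{-1}\sum_g\chi_W(g^{-1})g$. It cuts out a summand $M_W$ of $\rl(\Perf A')$, with generic stalk $W$ (or its dual, according to conventions) and special stalk $W^\Gamma$. By \eqref{theta} and Lemma \ref{artin},
\[
t(M_W)=-\frac1{|\Gamma|}\sum_g\chi_W(g^{-1})\on{ar}(g)=\dim W^\Gamma-\dim W-\Sw W=\on c(M_W).
\]
The middle equality is the usual formula for the Artin conductor \cite[Chapter VI]{Se}. Up to shift, the $M_W$ are multiples of all the remaining $P(\beta)$. This proves Theorem \ref{C}. \qed

\subsection{A criterion for admissibility}

\begin{lem}\label{kernels}
Let $\cA_1,\cA_2$ be coherent algebras on projective $S$-schemes, with $\Perf\cA_2=\Coh\cA_2$. Then
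\[
\Fun_A(\Perf\cA_1,\Perf\cA_2)=\Coh(\cA_1^\op\boxtimes_A\cA_2).
\]
\end{lem}

\begin{proof}
Regard both algebras as living on projective spaces over $A$. Functors from $\Perf\cA_1$ to quasi-coherent $\cA_2$-complexes are given by quasi-coherent kernels $M$. The objects $\cA_1(n)$ generate $\Perf\cA_1$. So $M$ defines a functor to $\Coh\cA_2$ exactly when all the complexes $\on{pr}_{2*}M(n,0)$ are bounded and coherent. By Beilinson's resolution of the diagonal, this holds exactly when $M$ is bounded and coherent.
\end{proof}

\begin{prop}\label{kunneth}
Let $q_1:Y_1\to S$ and $q_2:Y_2\to S$ be projective, with $Y_1$ and $Y_2$ regular. Then
\[
R\Gamma\big(S,\rl\Fun_A(\Perf Y_1,\Perf Y_2)\big)\longrightarrow
\Hom_{\Ql(\beta)}\big(\rl\Perf Y_1,\rl\Perf Y_2\big)
\]
is an equivalence.
\end{prop}

\begin{proof}
Let $W=Y_1\times_SY_2$, with projection $h:W\to Y_2$. By Lemma \ref{kernels}, the functor category is $\Coh(W)$. Its motivic realization is $q_{2*}h_*\GGL_W$, where $\GGL$ represents $G$-theory. Neither $G$-theory nor $KH$ sees the derived structure of $W$.

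Jin \cite[\S3.1]{Jin} proves that proper push-forward $h_*\GGL_W\to\GGL_{Y_2}$ is adjoint to an isomorphism $\GGL_W\simeq h^!\GGL_{Y_2}$. Also $\GGL_{Y_2}=\KGL_{Y_2}$, since $Y_2$ is regular.

A kernel acts by pull-back, tensor product and push-forward. So the action is $q_{2*}$ of the pairing
\[
h_*\GGL_W\otimes h_*\KGL_W\to h_*\GGL_W\to\KGL_{Y_2},
\]
where $h_*\KGL_W=q_2^*q_{1*}\KGL_{Y_1}$ by proper base change. By Jin's theorem, the adjoint of this pairing is the duality isomorphism
\[
h_*h^!\KGL_{Y_2}\simeq\underline{\Hom}_{\KGL}(h_*\KGL_W,\KGL_{Y_2}).
\]
Applying $q_{2*}$, we find that the action identifies the motivic realization of $\Coh(W)$ with
\[
\underline{\Hom}_{\KGL}(q_{1*}\KGL_{Y_1},q_{2*}\KGL_{Y_2})=\underline{\Hom}(q_{1*}\mathbf 1,q_{2*}\KGL_{Y_2}).
\]

The motive $q_{1*}\mathbf 1$ is constructible. So $\underline{\Hom}(q_{1*}\mathbf1,-)$ preserves colimits and commutes with $\ell$-adic realization. Realizing and taking global sections proves the claim.
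\end{proof}

\begin{prop}\label{criterion}
Let $\sT$ be regular. Suppose that the class of the identity in $K_0(\End_A\sT)\otimes\mathbb Q$ is a linear combination of classes of functors that factor through $\Perf Y$, for regular projective $S$-schemes $Y$. Then $\sT$ is admissible.
\end{prop}

\begin{proof}
Form the graded $\Ql$-linear category whose objects are dg-categories and whose morphisms are $H^*(S,\rl\Fun_A(-,-))$. The realization $\rl$ is a functor on it, given on morphisms by the maps $\alpha$.

The hypothesis makes $\sT$ a retract of some $\Perf Y$ in this category, where $Y$ is a finite disjoint union of the given schemes. The same then holds for $\sV$. By Proposition \ref{kunneth}, $\rl$ is fully faithful on the objects $\Perf Y$, hence on their retracts.

Finally, $\rl\sT$ is a retract of $\rl\Perf Y$. The latter lies in $\cS_L$ for large $L$, by Grothendieck's monodromy theorem.
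\end{proof}

\section{Coherent algebras}\label{s6}

\subsection{Strata}

\sssec{}\label{strata}
Let $\cA\ne0$ be a coherent algebra on a projective $S$-scheme. Let $\bar\cA$ be its quotient by the largest nilpotent ideal, and let $C$ be the relative spectrum of the centre of $\bar\cA$. Then $C$ is reduced and projective over $S$, and $\bar\cA$ is central simple at its generic points.

A \emph{stratum} of $\cA$ is a non-empty, connected, regular affine open $U\subset C$ over which $\bar\cA$ is Azumaya. If $J$ is the ideal of $C\smallsetminus U$, then $\cA^U:=\bar\cA/J\bar\cA$ is a proper quotient of $\cA$.

Choose a stratum of $\cA$, then one of $\cA^U$, and so on. The process stops, by noetherianity. The scheme $Z$ of Theorem \ref{D} is the disjoint union of the strata obtained.

\sssec{}\label{devissage}
Let $U_1,U_2$ be strata of $\cA_1,\cA_2$. In this paragraph and in the inductions below, external products of algebras are underived.

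Every coherent module over $\cA_1^\op\boxtimes\cA_2$ has a finite filtration by modules over $\bar\cA_1^\op\boxtimes\bar\cA_2$. A module of the latter kind that vanishes on $U_1\times U_2$ is killed by a power of $J_1J_2$. It therefore has a finite filtration by modules over $(\cA_1^{U_1})^\op\boxtimes\cA_2$ or over $\cA_1^\op\boxtimes\cA_2^{U_2}$. This permits noetherian induction on pairs of quotient algebras.

\subsection{Regularity and admissibility}

From now on $\cA$ is as in Theorem \ref{D}. Put $\sT=\Perf\cA=\Coh\cA$ and $\cA^e=\cA^\op\boxtimes_A\cA$. By Lemma \ref{kernels}, $\End_A\sT=\Coh\cA^e$.

\begin{prop}\label{reg}
The dg-category $\sT$ is regular.
\end{prop}

\begin{proof}
Condition (R1) follows from projectivity. Condition (R2) is Lemma \ref{kernels} with $\cA_2=A$, applied to $\cA$ and $\cA^\op$. We prove (R3).

\emph{Step 1.} Let $\Delta\in\Coh\cA^e$ be the diagonal. By smoothness, $\Delta_\eta$ is a retract of $N_\eta$ for some $N\in\Perf\cA^e$. Clearing denominators, we get maps $\Delta\to N\to\Delta$ with composite $\pi^m$.

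So, modulo $\Perf\cA^e$, the object $\Delta$ is a summand of $\Delta/\pi^m$, which is an iterated extension of copies of $\Delta/\pi$. The category $\Perf\cA^e$ is generated by kernels of functors factoring through $\Perf A$. It remains to treat $\Delta/\pi$, which is a module over $\cA_s^\op\boxtimes_k\cA_s$.

\emph{Step 2.} We claim that, for quotients $\cA_1,\cA_2$ of $\cA_s$, the category $\Coh(\cA_1^\op\boxtimes_k\cA_2)$ is generated by the products $M_1\boxtimes_kM_2$ of coherent modules.

Use the induction of \S\ref{devissage}. We may assume that $\cA_a=\bar\cA_a$, and work modulo the complexes vanishing on $U_1\times_kU_2$. This scheme is smooth and affine, because $k$ is perfect. The algebra on it is Azumaya, so its bounded derived category is generated by the free module. That module is the restriction of $\cA_1\boxtimes_k\cA_2$, which proves the claim.

Each $M_1\boxtimes_kM_2$ is the kernel of a functor $\sT\to\Perf k\to\sT$. This gives (R3).
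\end{proof}

\begin{prop}\label{geom}
The group $K_0(\Coh\cA^e)\otimes\mathbb Q$ is spanned by the classes of functors that factor through $\Perf Y$, with $Y$ regular and projective over $S$.
\end{prop}

\begin{proof}
We show that the span contains every coherent module $M$ over $\cA_1^\op\boxtimes\cA_2$, for all quotients $\cA_1,\cA_2$ of $\cA$. By \S\ref{devissage}, we may assume that $\cA_a=\bar\cA_a$, and that the claim holds for modules vanishing on a product of strata.

Choose strata $U_a$. By de Jong's theorems \cite[Theorems 4.1 and 6.5]{dJ}, the closure of $U_a$ has a regular projective alteration $f_a:Y_a\to\overline U_a$ whose function field splits $\cA_a$. Shrink $U_a$ so that $f_a$ is finite and free of degree $d_a$ over it, and so that the pull-back of $\cA_a$ is a matrix algebra there.

Extend the row module for $\cA_1$ and the column module for $\cA_2$ to coherent modules $F_1$ on $Y_1$ and $F_2$ on $Y_2$. By Lemma \ref{kernels}, they define functors
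\[
y:\sT\to\Perf Y_1,\qquad x:\Perf Y_2\to\sT.
\]
A coherent sheaf $\gamma$ on $Y_1\times_SY_2$ defines a functor $\Perf Y_1\to\Perf Y_2$. The kernel of $x\gamma y$ is
\[
(f_1\times f_2)_*\big(\gamma\otimes(F_1\boxtimes F_2)\big),
\]
and its cohomology sheaves are modules over $\cA_1^\op\boxtimes\cA_2$.

By Morita equivalence for matrix algebras, we can choose $\gamma$ with $\gamma\otimes(F_1\boxtimes F_2)=(f_1\times f_2)^*M$ over $U_1\times U_2$. The kernel then restricts to $M^{\oplus d_1d_2}$ on $U_1\times U_2$. By localization, $[x\gamma y]-d_1d_2[M]$ is a combination of modules vanishing there. So $[M]$ lies in the span.
\end{proof}

\subsection{Proof of Theorem \ref{D}}

\sssec{}
By Propositions \ref{reg}, \ref{geom} and \ref{criterion}, $\sT$ is regular and admissible. Theorem \ref{C} gives $\Bl(\sT)=\on c(\rl\Coh\cA)$.

\sssec{}
Let $q:U\to S$ be a stratum. Quillen's d\'evissage and localization theorems, applied after each smooth base change, give a triangle
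\[
\rl\Coh(\cA^U)\longrightarrow\rl\Coh(\cA)\longrightarrow\rl\Perf(\bar\cA|_U).
\]
An Azumaya algebra and its base have the same $\mathbb Q$-linear additive invariants \cite{TVdB}. So the last term is $q_*\Ql(\beta)$.

Since $U$ is regular, absolute purity shows that $q_*\Ql$ is Verdier dual to $q_!\Ql$, up to a twist and an even shift. The number $\on c$ is invariant under duality, as one checks on $\mathcal P$. Hence
\[
\on c(q_*\Ql(\beta))=\chi_c(U_s)-\chi_c(U_{\bar\eta})-\Sw H_c^*(U_{\bar\eta},\Ql).
\]
Summing over the strata proves the formula.

\sssec{}
Finally, let $\iota:\sT'\to\sT$ be fully faithful, with left adjoint $\iota^l$ and right adjoint $\iota^r$. Condition (R1) passes to $\sT'$.

Given $M:\sT'^{\op}\to\Perf A$, the functor $M\circ\iota^l$ is represented by some $x\in\sT$. Then $\iota^rx$ represents $M$. With the dual argument, this gives (R2).

The exact functor $F\mapsto\iota^rF\iota$ preserves the identity and all the factorizations considered above. So $\sT'$ satisfies (R3) and the hypothesis of Proposition \ref{criterion}. It is therefore regular and admissible. \qed

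\end{document}
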